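\documentclass[10pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,titlesec}
\titleformat{\section}{\large\bfseries}{\thesection}{1em}{}
\titleformat{\subsection}[runin]{\bfseries}{\thesubsection.}{0.5em}{}[.]
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}{Definition}[section]
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\F}{\mathcal F}
\newcommand{\W}{\mathcal W}
\newcommand{\vt}{\vartheta}
\newcommand{\vs}{\varsigma}
\newcommand{\dd}{\,\mathrm d}

\begin{document}
\title{\bf Vortex Sheets for the Nonisentropic Euler Equations:\\ Existence and Nonuniqueness at Every Mach Number}
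\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that compressible vortex sheets persist as sharp interfaces without any stability condition. In every dimension $d\ge2$, smooth compatible data with a nonzero velocity jump generate, for a short time, a solution of the nonisentropic Euler equations with a $C^1$ front and with states that are continuous up to the front. The Rankine--Hugoniot conditions hold at every point, and all entropies are conserved. This includes the violently unstable subsonic and three-dimensional sheets. Uniqueness in this class always fails: even the unperturbed, supersonic planar sheet has infinitely many evolutions that stay arbitrarily close to it. The proof is a Nash iteration that corrugates the free boundary and transports the entropy exactly.

\vspace{2mm}
\noindent{\bf Keywords:} Nonisentropic fluid, compressible vortex sheet, free boundary, existence, nonuniqueness, convex integration.

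\vspace{2mm}
\noindent{\bf Mathematics Subject Classification:} 35L65, 35Q31, 35R35, 35A02, 76E17
\end{abstract}

\tableofcontents

\section{Introduction and the Main Results}

An ideal polytropic gas that fills $\R^d$, $d\ge2$, obeys the conservation laws
\begin{equation}\label{Euler}
\left\{\begin{aligned}
&\p_t\rho+\dive(\rho u)=0,\\
&\p_t(\rho u)+\dive(\rho u\otimes u)+\nabla p=0,\\
&\p_tE+\dive\big((E+p)u\big)=0,\qquad E=\tfrac12\rho|u|^2+\tfrac{p}{\gamma-1}.
\end{aligned}\right.
\end{equation}
The state $U=(p,u,s)$ consists of pressure, velocity, and entropy. The density $\rho$ is given by $p=\mathrm e^s\rho^\gamma$ with $\gamma>1$, and $c=\sqrt{\gamma p/\rho}$ is the sound speed. We write
\[
x=(x',x_d),\quad y=(t,x')\in\omega_T:=[0,T]\times\R^{d-1},\quad X=(t,x)\in\Omega_T:=[0,T]\times\R^d.
\]
The space-time gradient is $\p$, and $\hat b:=(1,b)$ for $b\in\R^d$. To a function $\varphi(y)$ we associate
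\[
\Gamma=\{x_d=\varphi\},\quad \Omega^\pm=\{\pm(x_d-\varphi)\ge0\},\quad \nu=(-\nabla_{x'}\varphi,1),\quad N=(-\p_t\varphi,\nu).
\]
Two flows $U^\pm$ in $\Omega^\pm$ form a vortex sheet with front $\varphi$ when
\begin{equation}\label{RH}
\p_t\varphi=u^+\cdot\nu=u^-\cdot\nu,\qquad p^+=p^-\qquad\text{on }\Gamma .
\end{equation}
The basic example is the planar sheet
\begin{equation}\label{planar}
\bar\varphi=0,\qquad \bar U^\pm=(\bar p,\bar u^\pm,\bar s^\pm)\ \text{ constant},\qquad \bar p>0,\quad \bar u^\pm_d=0 .
\end{equation}

We ask whether this structure persists in time, and whether the initial data determine it. We work in the natural class in which \eqref{RH} has its classical meaning.

\begin{definition}\label{def:sheet}
A \emph{$C^1$ vortex sheet} on $[0,T]$ consists of $\varphi\in C^1(\omega_T)$ with bounded gradient and of bounded continuous states $U^\pm$ on the closed sets $\Omega^\pm$, with $\inf p^\pm>0$, such that \eqref{RH} holds at every point of $\Gamma$. Moreover, the function equal to $U^\pm$ in $\Omega^\pm$ satisfies \eqref{Euler} and
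\begin{equation}\label{entropy}
\p_t\big(\rho\,\Upsilon(s)\big)+\dive\big(\rho\,\Upsilon(s)u\big)=0\qquad\text{for every }\Upsilon\in C(\R)
\end{equation}
in the sense of distributions in $(0,T)\times\R^d$.
\end{definition}

Such a solution has no shocks and no mixing zone. It satisfies the entropy inequality, and all its renormalized forms, with equality.

Throughout the paper, \emph{smooth} means $C^\infty$ with bounded derivatives of every order $\ge0$. Let $\varphi_0$ and $U_0^\pm$ be smooth, with $U_0^\pm$ extended to $\R^d$ so that $\inf p_0^\pm>0$. The classical theory \cite{Kato,Majda}, together with finite propagation speed, gives smooth solutions $U^{a\pm}$ of \eqref{Euler} in some slab $\Omega_{T_0}$ with data $U_0^\pm$.

\begin{definition}\label{def:CC}
The data $(U_0^\pm,\varphi_0)$ are \emph{compatible} if there is a smooth $\varphi^a$ on $\omega_{T_0}$, with $\varphi^a|_{t=0}=\varphi_0$, such that the traces on its graph $\Gamma^a$ of
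\begin{equation}\label{mismatch}
h^\pm:=N^a\cdot\hat u^{a\pm},\qquad h^0:=p^{a+}-p^{a-}
\end{equation}
vanish to infinite order at $t=0$. We call $\varphi^a$ a \emph{formal front}.
\end{definition}

These are the usual compatibility conditions of all orders, which the data of any smooth vortex sheet satisfy. They determine only the Taylor series of $\varphi^a$ at $t=0$. The main result is the following.

\begin{theorem}\label{thm}
Let $d\ge2$ and $\gamma>1$. Let $(U_0^\pm,\varphi_0)$ be smooth compatible data, and let $\varphi^a$ be any formal front. Assume that, for some $K\ge1$,
\begin{equation}\label{slip}
|u_0^+-u_0^-|\ge1/K\qquad\text{on }\{x_d=\varphi_0\},
\end{equation}
and that $T_0\ge1/K$, $p^{a\pm}\ge1/K$, and $\|U^{a\pm}\|_{C^{3d+8}}+\|\varphi^a\|_{C^{3d+8}}\le K$. For every $\varepsilon>0$ there is $T>0$, depending only on $d,\gamma,K,\varepsilon$, with the following property. For every $\delta>0$ there is a $C^1$ vortex sheet $(U^\pm,\varphi)$ on $[0,T]$ with data $(U_0^\pm,\varphi_0)$ such that
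\begin{equation}\label{close}
\sup_{\Omega^\pm}|U^\pm-U^{a\pm}|+\sup_{\omega_T}|\p(\varphi-\varphi^a)|\le\varepsilon,\qquad 0<\sup_{\omega_T}|\varphi-\varphi^a|<\delta .
\end{equation}
It is smooth where $|x_d-\varphi^a|>\varepsilon t$. In particular, the data generate infinitely many $C^1$ vortex sheets, with distinct fronts.
\end{theorem}

Thus the equations leave the motion of the front free beyond its Taylor series: for a short time, every formal front is a uniform limit of true fronts. Near a planar sheet the time interval is arbitrary, and the velocity jump decides uniqueness.

\begin{theorem}\label{thm2}
Let $d\ge2$ and $\gamma>1$, and consider a planar sheet \eqref{planar}.

{\rm(i)} Suppose that $\bar u^+\ne\bar u^-$. For all $T,\varepsilon>0$ there is $\delta>0$ such that smooth compatible data with $\|U_0^\pm-\bar U^\pm\|_{C^{4d+8}}+\|\varphi_0\|_{C^{4d+8}}\le\delta$ generate infinitely many $C^1$ vortex sheets on $[0,T]$ with $|U^\pm-\bar U^\pm|+|\p\varphi|\le\varepsilon$. This includes the unperturbed data $(\bar U^\pm,0)$.

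{\rm(ii)} If $\bar u^+=\bar u^-$, then \eqref{planar} is the only $C^1$ vortex sheet with its initial data.
\end{theorem}

The theory of smooth vortex sheets gives a very different picture. By Miles \cite{Miles58} and Fejer--Miles \cite{FM}, a planar sheet with $\bar u^+\ne\bar u^-$ is violently unstable if $d=3$, and also if $d=2$ and $|\bar u^+-\bar u^-|<(\bar c_+^{2/3}+\bar c_-^{2/3})^{3/2}$. See Xie--Zhao \cite{XZ} for nonlinear ill-posedness. For two-dimensional supersonic isentropic sheets, Coulombel--Secchi proved linear stability, existence, and uniqueness of sufficiently regular solutions \cite{CS04,CS08,CS09}. Building on \cite{MT}, Morando--Trebeschi--Wang \cite{MTW} proved existence for small perturbations of two-dimensional nonisentropic sheets under the conditions
\begin{equation}\label{stab}
|\bar u^+-\bar u^-|>(\bar c_+^{2/3}+\bar c_-^{2/3})^{3/2},\qquad |\bar u^+-\bar u^-|\ne\sqrt2\,(\bar c_++\bar c_-).
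\end{equation}
Outside the stable range, the existence theorems with a sharp front that we know require analytic data \cite{Har} or an additional physical effect, such as surface tension \cite{Stevens}. Theorem \ref{thm2} removes both conditions \eqref{stab} and the restriction $d=2$, at the price of regularity. It also shows that, under \eqref{stab}, the smooth solution is not isolated among vortex sheets with the same data.

Nonuniqueness of bounded entropy solutions goes back to De Lellis--Sz\'ekelyhidi \cite{DS10}. For Riemann data with shocks see \cite{CDK,KKMM}. Incompressible vortex sheet data were treated by Sz\'ekelyhidi \cite{Sz} and Mengual--Sz\'ekelyhidi \cite{MS}. For planar sheets of the barotropic system, nonuniqueness was proved by Krupa--Sz\'ekelyhidi \cite{KS} for a specially constructed pressure law, and by Horimoto \cite{Hor} for general pressure laws. In these works the sheet is replaced by a zone of bounded measurable oscillations. For the full system \eqref{Euler}, uniqueness of shock-free Riemann solutions containing a contact discontinuity is stated as an open question by Chiodaroli--Feireisl--Kreml--Markfelder \cite[\S\,2]{CFKM}. Theorem \ref{thm2} answers it negatively for every single contact discontinuity with a velocity jump, and does so within small, piecewise continuous perturbations. Continuous nonunique entropy solutions of the isentropic system are due to Giri--Kwon \cite{GK}, for data produced by their construction. Here the data are prescribed.

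The mechanism is friction. A finely corrugated front, with pressure in phase with its slope, transmits a mean tangential force between the two gases. This force works against the velocity jump and supplies energy to oscillations in a thin wedge around the front. That sound can draw energy from a vortex sheet is classical \cite{Miles57}. We use corrugations that travel supersonically with respect to both gases. Each side then carries an incoming and an outgoing sound wave, so displacement and pressure on the front can be prescribed independently. This is why no Lopatinski\u{\i} condition appears.

The organization into stages and steps is that of Nash \cite{Nash} and De Lellis--Sz\'ekelyhidi \cite{DS13}. The energy flux is relaxed together with the stress, as in \cite{DK,GK,Mark}. Oscillations along characteristic directions were used to build continuous solutions of one-dimensional systems in \cite{CVY}. Right inverses supported in a cone go back to Smith \cite{Smith}; see also \cite{OT}. The new points are the iteration at the free boundary, the exact transport of a variable entropy through all steps, and a starting subsolution whose defect grows continuously from zero.

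The results have some limitations. We obtain no H\"older exponent, and the oscillations extend along the whole front. We also say nothing about smooth solutions when \eqref{stab} fails.

The paper is organized as follows. In \S\,\ref{s2} we introduce the relaxed problem and a correction lemma. The first subsolution is constructed in \S\,\ref{s3}; only there is \eqref{slip} used. Section \ref{s4} contains the interior and boundary oscillations. In \S\,\ref{s5} we iterate and prove both theorems.

\section{The Relaxed Problem}\label{s2}

From now on $T\le T_0/2$ and $T\le1$. Unless stated otherwise, $C$ and the constants in $O(\cdot)$ depend only on $d,\gamma,K$. The symbol $o(1)$ refers to uniform convergence as a frequency $\lambda$ tends to infinity, everything else being fixed. We often omit the index $\pm$.

\subsection{Flux matrices and defects}
Let $\mathbb V$ be the space of $(d+2)\times(d+1)$ matrices $Z$ of the form below, with $\Pi$ symmetric. If $\gamma=1+2/d$, we require in addition that $\tr\Pi=2E$:
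\[
Z=\begin{pmatrix}\rho&m^{\sf T}\\ m&\Pi\\ E&Q^{\sf T}\end{pmatrix},\qquad
\F(U):=\begin{pmatrix}\rho&\rho u^{\sf T}\\ \rho u&\rho u\otimes u+pI\\ E&(E+p)u^{\sf T}\end{pmatrix}.
\]
For every $\gamma$ we have $\F(U)\in\mathbb V$. System \eqref{Euler} reads $\Div\F(U)=0$, where $\Div$ is the space-time divergence of the rows. Let $\mathbb D\subset\mathbb V$ be the subspace $\{\rho=0,\ m=0\}$. A pair $(Z,s)$ with $\rho>0$ determines a \emph{state} $U$, with density $\rho$, velocity $m/\rho$, and entropy $s$. It also determines a \emph{defect}
\[
D:=Z-\F(U)\in\mathbb D .
\]
For a covector $\xi=(\xi_t,\xi_x)$ put $\iota\xi:=(0,\xi_x,-\xi_t)\in\R^{d+2}$. If $\xi_x\ne0$, then
\begin{equation}\label{onto}
Z\mapsto Z\xi\quad\text{maps $\mathbb V$ onto $\R^{d+2}$ and $\mathbb D$ onto $\{0\}\times\R^{d+1}$.}
\end{equation}
Indeed, take $\rho=0$ and choose $m$, $\Pi$, $E=\frac12\tr\Pi$, and $Q$ in this order. We fix linear right inverses that are smooth in $\xi$.

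A Galilean boost with velocity $b$ acts on $\mathbb V$ and on $\mathbb D$ by
\[
B_bZ:=L_bZ\begin{pmatrix}1&b^{\sf T}\\0&I\end{pmatrix},\qquad L_b:=\begin{pmatrix}1&0&0\\ b&I&0\\ |b|^2/2&b^{\sf T}&1\end{pmatrix}.
\]
With $\xi^b:=(\xi\cdot\hat b,\xi_x)$ we have
\begin{equation}\label{boost}
B_b\F(p,u,s)=\F(p,u+b,s),\qquad (B_bZ)\xi=L_bZ\xi^b,\qquad \iota\xi=L_b\,\iota\xi^b .
\end{equation}

We describe defects in the rest frame of the gas. Let $\mathbb E$ be the space of triples $\mathsf h=(R,k,q)\in\mathrm{Sym}_d\times\R\times\R^d$, with $\tr R=2k$ if $\gamma=1+2/d$. Denote by $\mathsf h(U)\in\mathbb D$ the matrix with
\[
\Pi=R,\qquad E=k,\qquad Q=Ru+ku+cq .
\]
This defines an isomorphism $\mathbb E\to\mathbb D$ that is smooth in $U$, and $B_b\mathsf h(p,u,s)=\mathsf h(p,u+b,s)$.

\subsection{Elementary waves}
For a unit vector $n$ fix a unit vector $n^\perp\perp n$. An \emph{elementary wave} in the direction $n$ has a unit polarization $e$, a relative speed $v$, and two elements $\mathsf p,\mathsf r\in\mathbb E$. It is of one of two types:
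\[
\begin{array}{lllll}
\text{acoustic:}&e=n,&v=c,&\mathsf p=\mathsf a_n:=\big(n\otimes n+\frac{\gamma-1}2I,\,1,\,n\big),&\mathsf r=\mathsf r_n,\\[1mm]
\text{shear:}&e\perp n,&v=0,&\mathsf p=\mathsf s_e:=\big(e\otimes e,\,\frac12,\,0\big),&\mathsf r=0,
\end{array}
\]
where $\mathsf r_n:=\frac{\gamma+1}2\,(n\otimes n-n^\perp\otimes n^\perp,\,0,\,0)$.

\begin{lemma}\label{lem:wave}
Let $U_w$ arise from $U$ by keeping $s$ and adding to $(\rho,m)$ the increments $\dot\rho=\sqrt\rho\,w\,(e\cdot n)/c$ and $\dot m=\dot\rho\,u+\sqrt\rho\,w\,e$, where $w\in\R$ is small. With $\xi=(-u\cdot n-v,\,n)$,
\[
\F(U_w)=\F(U)+wZ_1+w^2\mathsf p(U)+O(|w|^3),\qquad Z_1\xi=0,\qquad(\mathsf p-\mathsf r)(U)\,\xi=0 .
\]
\end{lemma}

\begin{proof}
By \eqref{boost} we may take $u=0$. At fixed $s$,
\[
\Pi=\frac{m\otimes m}\rho+pI,\quad E=\frac{|m|^2}{2\rho}+\frac p{\gamma-1},\quad Q=\Big(\frac{c^2}{\gamma-1}+\frac{|m|^2}{2\rho^2}\Big)m,
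\]
with $p_\rho=c^2$ and $p_{\rho\rho}=(\gamma-1)c^2/\rho$. The linear terms are $\dot\Pi=c^2\dot\rho I$ and $(\dot E,\dot Q)=\frac{c^2}{\gamma-1}(\dot\rho,\dot m)$, so $Z_1\xi=0$. The quadratic terms give $\mathsf p$. Finally, $\mathsf p-\mathsf r=(R,k,q)$ satisfies $Rn=0$ and $cq\cdot n=vk$.
\end{proof}

The term $\mathsf r_n$ comes from the steepening of a sound wave. It will leave an oscillating stress, which shear waves absorb. Let $\mathcal N=\{\pm\mathrm e_i\}$ and $\mathcal S=\{\mathrm e_i\}\cup\{(\mathrm e_i\pm\mathrm e_j)/\sqrt2:\ i<j\}$, where $\mathrm e_1,\dots,\mathrm e_d$ is the standard basis.

\begin{lemma}\label{lem:dec}
There are $\mathsf d=(I,k_*,0)\in\mathbb E$ and $\eta_1>0$, depending only on $d$ and $\gamma$, with the following property. If $|\mathsf h-\varpi\mathsf d|\le\eta_1\varpi$ for some $\varpi\ge0$, and $|\omega_n|\le2^{d+2}$ for $n\in\mathcal N$, then
\[
\mathsf h=\sum_{n\in\mathcal N}\alpha_n(\mathsf a_n+\omega_n\mathsf r_n)+\sum_{e\in\mathcal S}\beta_e\mathsf s_e,\qquad 0\le\alpha_n,\beta_e\le C\varpi .
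\]
The $\alpha_n$ are linear functions of $\mathsf h$ alone, and the $\beta_e$ are polynomials in $\mathsf h$ and $(\omega_n)$.
\end{lemma}

\begin{proof}
Let $\mathbb E_0=\{(R,\frac12\tr R,0)\}$ and $\mathsf i=(I,d/2,0)$. The $\mathsf s_e$, $e\in\mathcal S$, span $\mathbb E_0$ and sum to $d\,\mathsf i$. Hence there are linear forms $\beta_e$ on $\mathbb E_0$ with $\sum\beta_e(\cdot)\mathsf s_e=\mathrm{id}$ and $\beta_e(\mathsf i)=1/d$. For small $\alpha_*>0$ put
\[
\mathsf d=\alpha_*\sum_{n\in\mathcal N}\mathsf a_n+\big(1-\alpha_*(2+d(\gamma-1))\big)\,\mathsf i ,
\]
which has the form $(I,k_*,0)$. In the coordinates $(\tr R-2k,q)$ on $\mathbb E/\mathbb E_0$, the class of $\mathsf a_n$ is $(d\frac{\gamma-1}2-1,\,n)$. These classes span $\mathbb E/\mathbb E_0$, also when $\gamma=1+2/d$. So there are linear forms $\alpha_n$ with $\mathsf h-\sum\alpha_n(\mathsf h)\mathsf a_n\in\mathbb E_0$ and $\alpha_n(\mathsf d)=\alpha_*$. The element $\mathsf h-\sum\alpha_n(\mathsf h)(\mathsf a_n+\omega_n\mathsf r_n)$ lies in $\mathbb E_0$, within $(C\alpha_*+C\eta_1)\varpi$ of $\varpi\mathsf i$. Take $\alpha_*$ and then $\eta_1$ small.
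\end{proof}

A direct computation gives
\begin{equation}\label{contact}
\F(U)\xi=p\,\iota\xi,\qquad \mathsf d(U)\xi=\iota\xi\qquad\text{whenever }\xi\cdot\hat u=0 .
\end{equation}

\subsection{The wedge and subsolutions}\label{s:wedge}
To compare flows with different fronts, put $U_\sharp^\pm(y,z)=U^\pm(y,\varphi(y)+z)$ for $\pm z\ge0$, and
\[
\dist\big((U,\varphi),(U',\varphi')\big):=\max_\pm\sup|U_\sharp^\pm-U_\sharp'^\pm|+\sup|\p(\varphi-\varphi')| .
\]
Let $\theta\in(0,\frac12)$ be a parameter, and let $\mathsf c^\pm(y)$ be the trace of $|\nu^a|c^{a\pm}$ on $\Gamma^a$. Define
\[
z=x_d-\varphi^a(y),\qquad \tau=t-\frac{|z|}{\theta\,\mathsf c^\pm(y)}\quad\text{for }\pm z\ge0,\qquad \W(\tau_0)=\{X\in\Omega_T:\ \tau\ge\tau_0\}.
\]
All oscillations will take place in the wedge $\W(0)$, where $|z|\le C\theta t$.

We need directions that point away from the front and into the wedge. Set $v_*=\frac\theta{16}\inf\mathsf c^\pm$. Take a partition of unity $\sum\psi_i(x')=1$ by lattice translates of one function, so fine that $\p_t\varphi^a(0,\cdot)$ oscillates by less than $v_*/4$ on each support. Choose $b_i^\pm\in\frac{v_*}4\mathbb Z\,\mathrm e_d$ whose last component is within $v_*/2$ of $\p_t\varphi^a(0,\cdot)\pm3v_*$ on $\supp\psi_i$. Only finitely many vectors occur.

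Let $\delta_1>0$ and $T$ be small, depending on $\theta$. On every line of direction $\hat b$, $|b-b_i^\pm|\le\delta_1$, that meets $\supp\psi_i$ in $\Omega_T$, we then have $2v_*\le\pm N^a\cdot\hat b\le4v_*$. Also, $|N^a\cdot\hat u^{a\pm}|\le CT$ and $\p\tau=(1,0)\mp N^a/(\theta\mathsf c^\pm)+O(T)$ in $\W(0)$. We may therefore fix $\delta_1$, independent of small $T$, so that the following holds whenever $\varphi|_{t=0}=\varphi_0$ and $\dist((U,\varphi),(U^a,\varphi^a))\le\delta_1$:
\begin{align}
&\pm N\cdot\hat b\ge v_*\ \text{ on these lines},\qquad \hat b\cdot\p\tau\ge\tfrac12\ \text{ on their parts in }\W(0),\label{G1}\\
&\hat u^\pm\cdot\p\tau\ge\tfrac12\quad\text{in }\W(0)\cap\Omega^\pm .\label{G2}
\end{align}
On $z=0$ this holds for both one-sided gradients of $\tau$. We also take $\delta_1$ so small that $U$ and $N$ stay in a compact set, away from vacuum, that depends only on $K$.

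\begin{definition}
A \emph{subsolution} consists of a smooth front $\varphi$ and smooth maps $(Z^\pm,s^\pm):\Omega^\pm\to\mathbb V\times\R$, with states $U^\pm$, such that
\begin{itemize}\itemsep0pt
\item[\rm(S1)] $\Div Z^\pm=0$ and $\hat u^\pm\cdot\p s^\pm=0$ in $\Omega^\pm$;
\item[\rm(S2)] $Z^+N=Z^-N$ on $\Gamma$, and the first entry of this vector is zero;
\item[\rm(S3)] $(Z^\pm,s^\pm,\varphi)=(\F(U_0^\pm),s_0^\pm,\varphi_0)$ at $t=0$;
\item[\rm(S4)] $\dist((U,\varphi),(U^a,\varphi^a))<\delta_1$.
\end{itemize}
\end{definition}

Call a covector \emph{horizontal} if its $x_d$-component vanishes. By (S2), $N\cdot\hat u^\pm=0$ on $\Gamma$, and there are a unique scalar $P(y)$ and a unique horizontal covector $f(y)$ with
\begin{equation}\label{friction}
Z^\pm N=\iota(PN+f),\qquad\text{hence}\qquad D^\pm N=\iota\big((P-p^\pm)N+f\big).
\end{equation}
We call $f$ the \emph{friction}. When a front is moved slightly, the old fields are understood to be extended smoothly across the old front.

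\subsection{The correction lemma}
For $g=(g_1,g_2,g_3)$ with values in $\R\times\R^d\times\R$, let $\mathcal Q_0(\p)g$ be the $\mathbb V$-valued field with entries
\[
\rho=\p_t^2g_1-\p_t\dive g_2+\tfrac2d\Delta g_3,\quad m=\p_t^2g_2-\tfrac2d\p_t\nabla g_3,\quad \Pi=\tfrac2d\p_t^2g_3\,I,\quad E=\p_t^2g_3,\quad Q=0 .
\]
Then $\Div\mathcal Q_0(\p)g=\p_t^3g$. By \eqref{boost}, the homogeneous quadratic symbol $\mathcal Q_b(\xi):=B_b\mathcal Q_0(\xi^b)L_b^{-1}$ satisfies
\begin{equation}\label{Q}
\big(\mathcal Q_b(\xi)g\big)\xi=(\xi\cdot\hat b)^3g,\qquad\text{that is,}\qquad \Div\mathcal Q_b(\p)=(\hat b\cdot\p)^3 .
\end{equation}

\begin{lemma}\label{lem:corr}
Let $(Z,s,\varphi)$ be a subsolution and $\tau_0>0$. Let $\varphi_\lambda=\varphi+o(1)$ be smooth fronts, and let $\widetilde Z^\pm_\lambda:\Omega_\lambda^\pm\to\mathbb V$ be smooth and satisfy {\rm(S2)}. Suppose that the fields and their domains are unchanged outside $\W(\tau_0)$. Let $\widetilde U_\lambda$ be the state of $(\widetilde Z_\lambda,s)$, and assume:
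\begin{itemize}\itemsep0pt
\item[\rm(a)] $\limsup_{\lambda\to\infty}\dist((\widetilde U_\lambda,\varphi_\lambda),(U^a,\varphi^a))<\delta_1$;
\item[\rm(b)] the functions $g_\lambda^\pm=\Div\widetilde Z_\lambda^\pm$, extended by zero outside $\Omega_\lambda^\pm$, are uniformly bounded, and their integrals over coordinate boxes of diameter $\le1$ tend to zero uniformly;
\item[\rm(c)] there are smooth $\Xi^\pm_\lambda:\Omega_\lambda^\pm\to\R^d$ with $\Xi_\lambda=o(1)$, with $\p\Xi_\lambda$ uniformly bounded, and with
\[
(\p_t+\tilde u_\lambda\cdot\nabla)\Xi_\lambda=\tilde u_\lambda-u+o(1).
\]
\end{itemize}
Then for large $\lambda$ there are subsolutions $(Z_\lambda,s_\lambda,\varphi_\lambda)$, unchanged outside $\W(\tau_0)$, with $Z_\lambda=\widetilde Z_\lambda+o(1)$ and $s_\lambda=s+o(1)$.
\end{lemma}

\begin{proof}
Fix a side, and put $g=\psi_ig_\lambda^\pm$. For $|b-b_i^\pm|\le\delta_1$ let
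\[
I_bg(X)=\int_0^\infty\frac{r^2}2\,g(X-r\hat b)\dd r .
\]
By \eqref{G1}, the relevant lines cross $\Gamma_\lambda$ at most once, transversally and into $\Omega_\lambda^\pm$, and they do not leave $\W(\tau_0)$ as $t$ increases. Moreover, $g$ vanishes near $t=0$. So $I_bg$ is smooth on $\Omega_\lambda^\pm$, is supported in $\W(\tau_0)$, and vanishes on $\Gamma_\lambda$ with its derivatives of order $\le2$. By \eqref{Q}, the field $\mathcal Q_b(\p)I_bg$ has divergence $g$, and it vanishes on $\Gamma_\lambda$.

Average this field in $b$ against a smooth probability density supported in $|b-b_i^\pm|<\delta_1$. The substitution $(t,x)=r\hat b$ shows that the average is a convolution $\mathcal K_i*g$. The kernel $\mathcal K_i$ is a sum of second derivatives of functions $t^{2-d}\Phi(x/t)\mathbf 1_{t>0}$ with $\Phi\in C_c^\infty$. It is thus homogeneous of degree $-d$ on $\R^{1+d}$, and integrable on $\{t\le T\}$. Only finitely many kernels occur. Approximating them and the $\psi_i$ by step functions, we obtain from (b) that $\mathcal K_i*(\psi_ig_\lambda)=o(1)$, uniformly in $i$. The supports have bounded overlap, so
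\[
Z_\lambda:=\widetilde Z_\lambda-\sum_i\mathcal K_i*(\psi_ig_\lambda)=\widetilde Z_\lambda+o(1)
\]
is divergence free and satisfies (S2).

The velocity $u_\lambda$ of $Z_\lambda$ is smooth, and $\hat u_\lambda$ is tangent to $\Gamma_\lambda$. Define $s_\lambda$ by transporting $s_0$ along it. By \eqref{G2}, $s_\lambda=s$ outside $\W(\tau_0)$. Since $\p\Xi_\lambda$ is bounded, (c) also holds with $u_\lambda$ in place of $\tilde u_\lambda$. Hence
\[
\hat u_\lambda\cdot\p\,(s-\Xi_\lambda\cdot\nabla s)=\hat u\cdot\p s+o(1)=o(1)\qquad\text{in }\Omega^\pm_\lambda .
\]
Integration along particle paths gives $s_\lambda=s+o(1)$.
\end{proof}

\section{The Initial Subsolution}\label{s3}

In this section $C_\theta$ denotes constants that may also depend on $\theta$.

\begin{proposition}\label{prop:init}
For every $\theta\in(0,\frac12)$ and all $T$ small enough, depending on $d,\gamma,K,\theta$, there are a subsolution with front $\varphi^a$ and a smooth nondecreasing function $G$, zero on $(-\infty,0]$ and positive on $(0,T]$, such that
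\[
|D-G(\tau)\mathsf d(U)|\le\big(C\theta+C_\theta\sqrt T\,\big)G(\tau),\qquad G(T)+\sup|U-U^a|\le C_\theta T .
\]
\end{proposition}

The proof occupies the rest of this section, where we write $N,\nu$ for $N^a,\nu^a$.

\subsection{A scale of flat functions}
Set $J=d+2$ and $\mu=2d+4$. With $h=(h^+,h^-,h^0)$ from \eqref{mismatch}, let
\[
g(t)=\mathrm e^{-1/t}+\sup\big\{|\p^\alpha h(t',x')|:\ t'\le t,\ x'\in\R^{d-1},\ |\alpha|\le\mu+J+1\big\}.
\]
Then $g\le C$, and $g$ is nondecreasing and smaller than every power of $t$ near $0$. Let $G_0(t)$ be the average of $g(rt)$ against a smooth probability density in $r$ supported in $(1,2)$. Put $G_0=0$ for $t\le0$. Then $G_0$ is smooth and nondecreasing, and $g\le G_0\le C$. Define
\[
G_{j+1}(t)=\int_0^tG_j,\qquad G:=G_\mu,\qquad H_j:=(G_jG_{j+1})^{1/2}.
\]
For $0\le t\le T$, $r\ge0$, $0\le i\le j$, and $|\alpha|\le J$ we have
\begin{equation}\label{scale}
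G_{j+1}\le tG_j,\qquad r^iG_{j-i}(t-r)\le i!\,G_j(t),\qquad |\p^\alpha h|\le G_{\mu+1}(t),\qquad \int_0^tH_j\le H_{j+1}.
\end{equation}
The first three follow from monotonicity and Taylor's formula, and the last from the Cauchy--Schwarz inequality. Also $\int_0^tG_j^2\le H_j^2$ and $G_{j+1}\le H_j\le\sqrt t\,G_j$.

\subsection{The Euler equations with a prescribed stress}
In the next formulas, $\rho^\pm$ and $c^\pm$ are the traces on $\Gamma^a$ of the density and sound speed of $U^{a\pm}$. Let $\mathsf n=\nu/|\nu|$, and let $V(y)$ be the part of $u^{a+}-u^{a-}$ on $\Gamma^a$ that is orthogonal to $\mathsf n$. By \eqref{slip} and compatibility, $|V|\ge1/(2K)$ for small $T$. Put
\begin{equation}\label{stress}
\mathsf t=-k_*\theta\,(c^++c^-)\frac V{|V|^2},\qquad R=G(\tau)\,(I+\mathsf t\otimes\mathsf n+\mathsf n\otimes\mathsf t).
\end{equation}
On each side $\pm z\ge0$ we want a solution of
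\begin{equation}\label{forced}
\mathbb L(U):=\Big(\hat u\cdot\p p+\gamma p\dive u,\ \ \hat u\cdot\p u+\rho^{-1}(\nabla p+\dive R),\ \ \hat u\cdot\p s\Big)=0
\end{equation}
with data $U_0^\pm$. No boundary condition is imposed yet. With $\tau_1=t-|z|/\mathsf c^\pm$, define $U^\flat=U^a+\dot U$ by
\begin{equation}\label{profile}
\dot p=\frac{\theta G(\tau_1)-G(\tau)}{1-\theta^2},\qquad
\dot u=\frac{\pm1}{\rho^\pm c^\pm}\Big(\frac{\theta\,(G(\tau_1)-G(\tau))}{1-\theta^2}\,\mathsf n+\frac{G(\tau)}\theta\,\mathsf t\Big),\qquad\dot s=0 .
\end{equation}
On $z=0$, for both sides,
\begin{equation}\label{trace}
\dot u\cdot\nu=0,\qquad \dot p+G(t)=\frac\theta{1+\theta}\,G(t).
\end{equation}

Call a smooth function \emph{negligible} if it vanishes to infinite order at $t=0$ and its derivatives of order $j\le2$ are bounded by $C_\theta\sqrt t\,G_{\mu-j}(t)$. This property is preserved under multiplication by smooth functions of $C^2$ norm at most $C_\theta$. The functions $h$ and $G(t)^2$ are negligible.

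\begin{lemma}\label{lem:forced}
For small $T$, \eqref{forced} has on each side a smooth solution $U$ with data $U_0^\pm$ such that $\|U\|_{C^3}\le C_\theta$ and $W:=U-U^\flat$ is negligible.
\end{lemma}

\begin{proof}
On $z=0$ we have $\nabla\tau=\mp\mathsf n/(\theta c^\pm)$ and $\nabla\tau_1=\mp\mathsf n/c^\pm$, while $\hat u^a\cdot\p\tau$ and $\hat u^a\cdot\p\tau_1$ differ from $1$ by multiples of $h^\pm$. Insert \eqref{stress} and \eqref{profile} into \eqref{forced}. The coefficients of $G'(\tau)$ and $G'(\tau_1)$ cancel when $z$, $h^\pm$, and $\dot U$ are set equal to zero. Hence $\mathcal R:=\mathbb L(U^\flat)$ is a combination, with coefficients bounded in $C^J$, of
\[
G_\mu(\tau_*),\qquad z\,G_{\mu-1}(\tau_*),\qquad h^\pm G_{\mu-1}(\tau_*),\qquad\text{where }\tau_*\in\{\tau,\tau_1\}.
\]
Use the coordinates $(t,x',z)$. An $x'$-derivative of $G_j(\tau_*)$ lowers $j$ by one and produces a factor $z$. With $\mathsf c_*=2\sup\mathsf c^\pm$, \eqref{scale} therefore gives, for $|\alpha|+|\beta|\le J$,
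\begin{equation}\label{resid}
|\p_{x'}^\alpha\p_{t,z}^\beta\mathcal R|\le C_\theta\,G_{\mu-|\beta|}(t-|z|/\mathsf c_*)+C_\theta\,G_{\mu+1}(t)\,\mathbf 1_{|z|\le\mathsf c_*t}.
\end{equation}
Let $\|F\|$ be the supremum over $x_0'$ of the $L^2(\mathrm dx'\mathrm dz)$ norm of $\mathrm e^{-|x'-x_0'|}F$. Then
\begin{equation}\label{resid2}
\|\p_{x'}^\alpha\p_z^j\mathcal R(t)\|\le C_\theta H_{\mu-j}(t)\qquad\text{for }|\alpha|+j\le J .
\end{equation}

Extend $\dot U$, $R$, and $\mathcal R$ across $z=0$ by Seeley's reflection in $z$ \cite{Seeley}. This preserves smoothness, flatness at $t=0$, the $C^k$ bounds, and \eqref{resid2}. Solve $\mathbb L(U)=\mathbb L(U^\flat)-\mathcal R$ in the whole space with data $U_0^\pm$. The right-hand side vanishes on the physical side. The system is symmetrizable hyperbolic, and its data and source terms are bounded in $C^{2d+3}$. By \cite{Kato,Majda} and finite propagation speed, there is a smooth solution for a time depending only on these bounds, and it is bounded in uniformly local $H^{2d+3}$. Using the equation for time derivatives, we get $\|U\|_{C^{J+1}}\le C_\theta$.

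The difference $W$ has zero data and solves a linear symmetrizable system $\p_tW+\sum A_l\p_lW+BW=-\mathcal R$ with coefficients bounded in $C^J$. In particular, $W$ is flat at $t=0$. Let $\mathcal E_j$ be the sum of $\|\p_{x'}^\alpha\p_z^iW\|$ over $i\le j$ and $|\alpha|+i\le J$. A commutator with $\p_{x'}^\alpha\p_z^i$ contains at most $|\alpha|+i$ derivatives of $W$, of which at most $i+1$ are in $z$. The energy estimate thus gives
\[
\mathcal E_j(t)\le C_\theta\int_0^t\big(\mathcal E_{\min(j+1,J)}+H_{\mu-j}\big),\qquad 0\le j\le J .
\]
Gronwall's lemma for $j=J$, and then descending induction, yield $\mathcal E_j\le C_\theta H_{\mu+1-j}$. By the one-dimensional Sobolev inequality in each variable,
\[
|\p_{x'}^\alpha\p_z^jW|\le C\mathcal E_{j+1}\le C_\theta H_{\mu-j}\le C_\theta\sqrt t\,G_{\mu-j}\qquad\text{for }|\alpha|+j\le2 .
\]
The bounds with time derivatives follow from the equation and \eqref{resid}.
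\end{proof}

\subsection{The energy flux}
Let $U$ be as in Lemma \ref{lem:forced}, and put
\[
k=k_*G(\tau),\qquad q=\int_z^{\pm\infty}\big(\p_tk+\dive(ku)+R:\nabla u\big)\dd z' .
\]
Let $Z$ be the sum of $\F(U)$ and the element of $\mathbb D$ with $\Pi=R$, $E=k$, and $Q=Ru+ku+q\mathrm e_d$. By \eqref{forced}, $\Div\F(U)=-(0,\dive R,u\cdot\dive R)$. Hence $\Div Z=0$ on each side.

The integrand in $q$ has the form $k_*G'(\tau)(1+b_1)+G(\tau)b_2$. In the wedge, $b_1$ and $b_2$ are bounded in $C^2$ by $C_\theta$, and $|b_1|\le C_\theta t$. Substitute $z'=\pm\theta\mathsf c^\pm r$ and use \eqref{scale}. We find that $|q|\le(C\theta+C_\theta T)G(\tau)$, and that $q|_{z=0}\mp k_*\theta\mathsf c^\pm G(t)$ is negligible. Since $|\mathsf t|\le C\theta$,
\begin{equation}\label{def0}
|Z-\F(U)-G(\tau)\mathsf d(U)|\le(C\theta+C_\theta T)\,G(\tau).
\end{equation}

On $z=0$, the function $N\cdot\hat u^\pm$ is negligible by \eqref{trace} and Lemma \ref{lem:forced}. So is $p^\pm+G-P_0$, where $P_0:=p^{a+}+\frac\theta{1+\theta}G$. Therefore $Z^\pm N=F^\pm+\mathfrak h^\pm$, with $\mathfrak h^\pm$ negligible and
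\[
F^\pm=\Big(0,\ \ P_0\nu+G|\nu|\,\mathsf t,\ \ P_0\,\p_t\varphi^a+G|\nu|\big(\mathsf t\cdot u^{a\pm}\pm k_*\theta c^\pm\big)\Big).
\]
The choice of $\mathsf t$ in \eqref{stress} gives $F^+=F^-$. In physical terms, the work of the friction equals the energy that flows into the two halves of the wedge.

\subsection{The exact jump conditions}
It remains to remove $\mathfrak h^\pm$. Fix a side and an index $i$, and let $b=b_i^\pm$. At the points $X=(y,\varphi^a(y))+r\hat b$ with $r\ge0$ and $x'\in\supp\psi_i$, define
\[
\Psi_i(X)=\frac{r^2}2\,\Big(\frac{\psi_i\,\mathfrak h^\pm}{N\cdot\hat b}\Big)(y),
\]
and let $\Psi_i=0$ elsewhere. By \eqref{G1} and the flatness of $\mathfrak h^\pm$, this function is smooth on $\pm z\ge0$. Since $(\hat b\cdot\p)^3\Psi_i=0$, the field $Z_i:=\mathcal Q_b(\p)\Psi_i$ is divergence free. On $\Gamma^a$ we have $\p r=N/(N\cdot\hat b)$, so \eqref{Q} gives $Z_iN=\psi_i\mathfrak h^\pm$. If $t$ is the time of $X$, then $\tau(X)\ge t-r/2$ by \eqref{G1}. Hence, by \eqref{scale},
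\[
|Z_i(X)|\le C_\theta\sqrt T\sum_{j\le2}r^jG_{\mu-j}(t-r)\le C_\theta\sqrt T\,G(t-r/2)\le C_\theta\sqrt T\,G(\tau).
\]
The field $Z-\sum_iZ_i$ is divergence free and satisfies (S2). Its velocity differs from $u$ by at most $C_\theta\sqrt T\,G(\tau)$. Transport $s_0$ along this new velocity. By \eqref{G2}, $G(\tau)$ is nondecreasing along particle paths, so the entropy also changes by at most $C_\theta\sqrt T\,G(\tau)$. Together with \eqref{def0}, \eqref{profile}, and $G(T)\le CT$, this proves Proposition \ref{prop:init}. \qed

\section{Interior and Boundary Oscillations}\label{s4}

In this section a subsolution $(Z,s,\varphi)$ and a number $\tau_0>0$ are given. All new subsolutions are unchanged outside $\W(\tau_0)$. The amplitudes $\sigma$ are assumed to be less than a small constant depending on $d,\gamma,K$. We also assume that a change of size $C\sup\sigma$ preserves (S4), so that hypothesis (a) of Lemma \ref{lem:corr} holds. It is essential that the constants $C$ do not depend on derivatives of the subsolution.

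\subsection{Interior waves}

\begin{lemma}\label{lem:int}
Fix an elementary wave. Let $\sigma\ge0$ be smooth and supported in $\W(\tau_0)$, at positive distance from $\Gamma$. For every $\delta>0$ there are a subsolution with the same front and a smooth function $\omega$, $|\omega|\le2^{d+2}$, such that
\[
|U'-U|\le C\sigma+\delta,\qquad |D'-D+\sigma^2(\mathsf p+\omega\mathsf r)(U)|\le C\sigma^3+\delta .
\]
\end{lemma}

\begin{proof}
We work on one side. Take $\chi_j(X)=\chi(X/\ell-j)$, $j\in\mathbb Z^{d+1}$, with $\chi\in C_c^\infty((-1,1)^{d+1})$ and $\sum\chi_j^2=1$. The mesh $\ell$ is small. In this proof $O(\ell)$ may depend on the subsolution, but not on $\lambda$. Let $k_j\in\{1,\dots,2^{d+1}\}$ label the class of $j$ modulo $2$, so that $k_i\ne k_j$ if $i\ne j$ and $\chi_i\chi_j\not\equiv0$. For the cubes that meet $\supp\sigma$, choose constants $v_j$ with
\[
\ell\le v_j-(u\cdot n+v)\le O(\ell)\qquad\text{on }\supp\chi_j .
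\]
Put $\vt_j=\lambda k_j(n\cdot x-v_jt)$ and
\begin{gather*}
w=\sqrt2\,\sigma\sum_j\chi_j\cos\vt_j,\qquad
\dot\rho=\sqrt{2\rho}\,\sigma\,(e\cdot n)\sum_j\frac{\chi_j\cos\vt_j}{v_j-u\cdot n},\qquad
\dot m=\dot\rho\,u+\sqrt\rho\,w\,e,\\
\Xi_\lambda=-\sqrt{2/\rho}\;\sigma\,e\sum_j\frac{\chi_j\sin\vt_j}{\lambda k_j(v_j-u\cdot n)} .
\end{gather*}
We have $w^2=\sigma^2(1+\omega)$, where
\[
\omega=\sum_{i,j}\chi_i\chi_j\cos(\vt_i+\vt_j)+\sum_{i\ne j}\chi_i\chi_j\cos(\vt_i-\vt_j),\qquad|\omega|\le2^{d+2}.
\]
Let $\F'$ be the differential of $\F$ with respect to $(\rho,m)$ at fixed $s$. The field
\begin{equation}\label{Zflat}
\F'(U)(\dot\rho,\dot m)+\sigma^2\omega\,(\mathsf p-\mathsf r)(U)
\end{equation}
is a sum, with bounded overlap, of terms $A(X)\cos(\lambda\xi\cdot X)$. Each $\xi$ is constant. On $\supp A$ it equals $k(-u\cdot n-v,n)+O(\ell)$, with $\xi_x=kn$ and $1\le|k|\le2^{d+2}$. By Lemma \ref{lem:wave}, $A\xi=O(\ell)$. The first entry of $A\xi$ vanishes exactly, by the choice of $\dot\rho$. By \eqref{onto}, we can add to each $A$ a smooth $\mathbb D$-valued term of size $O(\ell)$, with no larger support, so that $A\xi=0$. Let $\widetilde Z_\lambda$ be the sum of $Z$ and the modified field \eqref{Zflat}. Its divergence is $\sum(\Div A)\cos(\lambda\xi\cdot X)$, so hypothesis (b) of Lemma \ref{lem:corr} holds.

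For (c), note that
\[
\tilde u_\lambda-u=\frac{\sqrt\rho\,w}{\rho+\dot\rho}\,e,\qquad \hat u\cdot\p\,\Xi_\lambda=\frac w{\sqrt\rho}\,e+o(1),\qquad e\cdot\nabla\Xi_\lambda=-\frac{\dot\rho}\rho\,e+o(1).
\]
These give $(\p_t+\tilde u_\lambda\cdot\nabla)\Xi_\lambda=\tilde u_\lambda-u+o(1)$. So Lemma \ref{lem:corr} applies. By Lemma \ref{lem:wave}, the new defect is
\[
D+\sigma^2\omega(\mathsf p-\mathsf r)(U)-w^2\mathsf p(U)+O(\sigma^3)+O(\ell)+o(1).
\]
Choose $\ell$ small and then $\lambda$ large.
\end{proof}

\subsection{Boundary layers}
Let $\zeta$ be a constant horizontal covector. We use the fast variables
\begin{equation}\label{fast}
\vt=\lambda\,\zeta\cdot X,\qquad \vs=\lambda\,(x_d-\varphi(y)).
\end{equation}
Fix $\Theta\in C_c^\infty(\R;[0,1])$ with $\Theta=1$ on $[-1,1]$. In formulas for profiles, $Z,U,D$ denote the traces on $\Gamma$, which are functions of $y$.

A \emph{layer} consists of a smooth amplitude $a(y)$, $|a|\le\frac12$, and of smooth profiles $\mathbf Z^\pm(y,\vt,\vs)\in\mathbb V$ and $\Xi^\pm(y,\vt,\vs)\in\R^d$ that are $2\pi$-periodic in $\vt$. We require that $(\mathbf Z,\Xi)=(Z,0)$ for large $|\vs|$, uniformly in $y$, and that $(a,\mathbf Z,\Xi)=(0,Z,0)$ unless $(y,\varphi(y))\in\W(2\tau_0)$. With $\mathbf U,\mathbf D$ the state and defect of $(\mathbf Z,s)$, and with $N':=N-a\cos\vt\,\zeta$, we require further:
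\begin{itemize}\itemsep0pt
\item[(L1)] $\p_\vt\mathbf Z\,\zeta+\p_\vs\mathbf Z\,N=0$;
\item[(L2)] on the curve $\vs=a\sin\vt$ we have $\mathbf Z^+N'=\mathbf Z^-N'=:\mathbf F(y,\vt)$, with first entry zero;
\item[(L3)] $(\zeta\cdot\hat{\mathbf u})\,\p_\vt\Xi+(N\cdot\hat{\mathbf u})\,\p_\vs\Xi=\mathbf u-u$.
\end{itemize}

\begin{lemma}\label{lem:layer}
Given a layer, for large $\lambda$ there is a subsolution with front $\varphi_\lambda=\varphi+\lambda^{-1}a\sin\vt$ such that, with the substitution \eqref{fast},
\[
(U_\lambda,D_\lambda)=(U,D)+(\mathbf U,\mathbf D)-(U,D)|_\Gamma+o(1),\qquad Z_\lambda N_\lambda=\mathbf F+o(1)\ \text{ on }\Gamma_\lambda .
\]
\end{lemma}

\begin{proof}
Consider $Z(X)+\mathbf Z-Z|_\Gamma$ on $\Omega_\lambda^\pm$. By (L1), its divergence is uniformly bounded and supported within a distance $O(1/\lambda)$ of $\Gamma$. We have $N_\lambda=N'-\lambda^{-1}\sin\vt\,\p a$. By (L2), the flux of this field through $\Gamma_\lambda$ is $\mathbf F+\mathfrak h_\lambda^\pm$, where $\lambda\mathfrak h_\lambda^\pm$ and $\p\mathfrak h_\lambda^\pm$ are uniformly bounded. Use \eqref{onto} to write $\mathfrak h_\lambda^\pm=Y_\lambda^\pm N_\lambda$, and subtract $\Theta(\vs)Y_\lambda^\pm(y)$. This term is $o(1)$ and has uniformly bounded gradient. The resulting field satisfies (S2) and hypothesis (b) of Lemma \ref{lem:corr}. It is unchanged outside $\W(\tau_0)$ for large $\lambda$. By (L3), hypothesis (c) holds with $\Xi_\lambda=\lambda^{-1}\Xi$.
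\end{proof}

\subsection{Corrugation of the front}
Fix $\zeta_*>0$ such that $\zeta_*(|u|+c)\le\frac12$ on our compact set of states. The covectors
\begin{equation}\label{zeta}
\zeta=(1,\zeta_x),\qquad \zeta_x\in\{-\zeta_*\mathrm e_1,\ \zeta_*\mathrm e_1,\ \dots,\ \zeta_*\mathrm e_{d-1}\},
\end{equation}
form a basis of the horizontal covectors. The next lemma exchanges friction for oscillations of the front and of the pressure.

\begin{lemma}\label{lem:bdy}
Let $\zeta$ be one of the covectors \eqref{zeta}. Let $a(y)$ and $a_p(y)$ be smooth, and zero unless $(y,\varphi(y))\in\W(2\tau_0)$. Put $\sigma=|a|+|a_p|$. For every $\delta>0$ and all large $\lambda$, there is a subsolution with front $\varphi+\lambda^{-1}a\sin(\lambda\zeta\cdot X)$ such that
\begin{gather*}
|f'-f-\tfrac12aa_p\,\zeta|\le\delta,\qquad |U'-U|\le C\sigma+\delta,\\
|D'-D|\le C(\sigma^2+\sigma|D|)\,\mathbf 1_{|x_d-\varphi|\le\delta}+\delta .
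\end{gather*}
\end{lemma}

\begin{proof}
For every $L\ge1$ we shall construct a layer with
\begin{gather}
\mathbf F=\iota\big((P+a_p\cos\vt)N'+f+\tfrac12aa_p\,\zeta\big),\label{target}\\
|\mathbf U-U|\le C\sigma,\qquad|\mathbf D-D|\le C(\sigma^2+\sigma|D|+\sigma/L).\label{target2}
\end{gather}
The assertion then follows from Lemma \ref{lem:layer}, with $L$ large. The key fact is that the mean of \eqref{target} in $\vt$ equals $\iota(PN+f)=Z^\pm N$.

The two sides are treated separately, and $y$ is a parameter. All formulas below are smooth in $y$, and they give the trivial layer where $\sigma=0$. The vectors $\zeta_x$ and $\nu$ are uniformly independent. Let $e_\vt,e_\vs$ be the dual basis of the plane $\mathcal P$ that they span. There is a unique $b\in\mathcal P$ with $\zeta\cdot\hat b=N\cdot\hat b=0$, and $|b|\le C$. By \eqref{boost}, we may pass to the frame moving with velocity $b$, in which $\zeta$ and $N$ have no time component. Write
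\[
\nabla=\zeta_x\p_\vt+\nu\,\p_\vs,\qquad\nabla^\perp=e_\vs\p_\vt-e_\vt\p_\vs,\qquad \nu'=\nu-a\cos\vt\,\zeta_x .
\]
Then $\nabla\cdot\nabla^\perp=0$, and $\nu'\cdot\nabla^\perp$ is the derivative $\mathrm d/\mathrm d\vt$ along the curve $\mathcal C=\{\vs=a\sin\vt\}$. Condition (L1) now says that the entries $\mathbf m$, $\mathbf\Pi$, and $\mathbf Q$ are divergence free.

\smallskip\noindent\emph{Step 1: the sound waves.} Since $u\cdot\nu=0$, we have $u\cdot\nabla=\Lambda\p_\vt$ with $\Lambda=\zeta\cdot\hat u$. This number does not depend on the frame, and $\Lambda\ge\frac12+c|\zeta_x|$. Therefore $c|\zeta_x+\beta\nu|=\Lambda$ has two real, uniformly separated roots $\beta_1,\beta_2$. Put $\xi_i=\zeta_x+\beta_i\nu$ and $\phi_i=\vt+\beta_i\vs$, and define
\[
\Xi_1=\sum_{i=1,2}\alpha_i\xi_i\sin\phi_i,\qquad u_1=\Lambda\,\p_\vt\Xi_1,\qquad p_1=-\rho c^2\,\nabla\cdot\Xi_1=-\rho\Lambda^2\sum_{i=1,2}\alpha_i\cos\phi_i .
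\]
As $\xi_1\cdot\nu\ne\xi_2\cdot\nu$, there are unique $\alpha_i=O(\sigma)$ such that
\begin{equation}\label{lin}
\nu\cdot\Xi_1=a\sin\vt,\qquad p_1=a_p\cos\vt\qquad\text{on }\vs=0 .
\end{equation}
Each of the two plane waves in $U_1=(p_1,u_1,0)$ is an acoustic wave of Lemma \ref{lem:wave}, with $n=-\xi_i/|\xi_i|$. Hence each plane wave in $Z_1:=\mathrm d\F(U)U_1$ satisfies (L1).

\smallskip\noindent\emph{Step 2: density and velocity.} Set
\[
\Xi=\Theta(\vs/L)\,\Xi_1+\Theta(\vs)\,\frac\nu{|\nu|^2}\big(a\sin\vt-\nu\cdot\Xi_1(\vt,a\sin\vt)\big).
\]
By \eqref{lin}, the second term is $O(\sigma^2)$ in $C^1$. With $\nabla\Xi$ the Jacobian matrix, define
\[
\boldsymbol\rho=\rho\det(I-\nabla\Xi),\qquad\mathbf u=(I-\nabla\Xi)^{-1}u .
\]
Then (L3) holds, and $\mathbf m=\boldsymbol\rho\mathbf u$ is divergence free by Piola's identity. The function $\vs-\nu\cdot\Xi$ vanishes on $\mathcal C$ and has nonzero gradient. Its derivative along $\mathbf u$ is $\nu\cdot(I-\nabla\Xi)\mathbf u=\nu\cdot u=0$. So $\mathbf m\cdot\nu'=0$ on $\mathcal C$. Taylor's formula gives
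\begin{equation}\label{FU}
\F(\mathbf U)=\F(U)+\Theta(\vs/L)Z_1+O(\sigma^2+\sigma/L).
\end{equation}

\smallskip\noindent\emph{Step 3: stress and energy flux.} Let $A_1,A_3$ be scalar functions of $(\vt,\vs)$, and let $A_2$ take values in $\mathcal P^\perp$. Let $\Pi^\perp$ be symmetric and vanish on $\mathcal P$, and let $Q^\perp\in\mathcal P^\perp$. The fields
\begin{equation}\label{Airy}
\Pi_A=\nabla^\perp\otimes\nabla^\perp A_1+\nabla^\perp\otimes A_2+(\nabla^\perp\otimes A_2)^{\sf T}+\Pi^\perp,\qquad Q_A=\nabla^\perp A_3+Q^\perp
\end{equation}
are divergence free, and on $\mathcal C$
\begin{equation}\label{traction}
\Pi_A\nu'=\frac{\mathrm d}{\mathrm d\vt}(\nabla^\perp A_1+A_2),\qquad Q_A\cdot\nu'=\frac{\mathrm dA_3}{\mathrm d\vt}.
\end{equation}
The vector $\nabla^\perp\phi_i$ spans the orthogonal complement of $\xi_i$ in $\mathcal P$. Hence the entries $\Pi,Q$ of $Z_1$ have the form \eqref{Airy}, where $A_1,A_2,A_3,\Pi^\perp,Q^\perp$ are combinations of $\cos\phi_i$ and $\sin\phi_i$ with coefficients $O(\sigma)$. Multiply these five functions by $\Theta(\vs/L)$, and add the resulting fields \eqref{Airy} to the entries $\Pi,Q$ of $Z$. The sums agree with the corresponding entries of $Z+\Theta(\vs/L)Z_1$ up to $O(\sigma/L)$, and exactly near $\mathcal C$.

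We compare their flux with \eqref{target}. On $\mathcal C$, \eqref{lin} gives $\nu'\cdot(u+u_1)=O(\sigma^2)$. By \eqref{contact} and \eqref{friction},
\[
(Z+Z_1)N'=(p+a_p\cos\vt)\,\iota N'+DN'+O(\sigma^2)=\mathbf F+O(\sigma^2+\sigma|D|).
\]
The same bounds hold after two derivatives in $\vt$. By \eqref{traction}, the momentum and energy entries of the mismatch $\mathbf F-(Z+Z_1)N'$ have mean zero. Let $H(\vt)\in\R^d$ and $H_3(\vt)$ be their periodic primitives of mean zero. Add a constant multiple of $e_\vs$ to $H$ so that $\nu'\cdot H$ has mean zero, and let $H_1$ be the primitive of $\nu'\cdot H$ of mean zero. Put
\[
A_1=\Theta(\vs)\big(H_1-(\vs-a\sin\vt)\,\zeta_x\cdot H\big),\qquad A_2=\Theta(\vs)H^\perp,\qquad A_3=\Theta(\vs)H_3,
\]
where $H^\perp$ is the projection of $H$ on $\mathcal P^\perp$. On $\mathcal C$ we have $\p_\vt A_1=\nu\cdot H$ and $\p_\vs A_1=-\zeta_x\cdot H$, so $\nabla^\perp A_1+A_2=H$. The fields \eqref{Airy} of these potentials are $O(\sigma^2+\sigma|D|)$. By \eqref{traction}, adding them removes the mismatch exactly. This defines $\mathbf\Pi$ and $\mathbf Q$.

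The entry $\mathbf E$ does not occur in (L1)--(L3) in this frame. We choose it so that the entries of $\mathbf D-D$ satisfy $E=\frac12\tr\Pi$. Then $\mathbf Z\in\mathbb V$, and \eqref{target2} follows from \eqref{FU}.
\end{proof}

\section{Nash Iteration}\label{s5}

\subsection{One stage}
Let $G$ be as in Proposition \ref{prop:init}. A \emph{weight} is a uniformly continuous function $\kappa$ on $\Omega_T$ such that $2^{-j}G(\tau)\le\kappa\le G(\tau)$ for some $j$. Each stage halves the largest values of the defect.

\begin{proposition}\label{prop:stage}
There are $\eta_*,\epsilon_*,C_*>0$, depending only on $d,\gamma,K$, with the following property. Let $\kappa$ be a weight with $\kappa\le\epsilon\le\epsilon_*$, and let $0<\eta\le\eta_*$. Let a subsolution satisfy
\[
|D-\kappa\,\mathsf d(U)|\le\eta\kappa,\qquad\dist\big((U,\varphi),(U^a,\varphi^a)\big)<\delta_1-C_*\sqrt\epsilon .
\]
Then for every $\delta>0$ there are a weight $\kappa'\le\epsilon/2$ and a subsolution with
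\[
|D'-\kappa'\mathsf d(U')|\le(\eta+C_*\sqrt\epsilon\,)\kappa',\qquad \dist\big((U',\varphi'),(U,\varphi)\big)\le C_*\sqrt\epsilon,\qquad\sup|\varphi'-\varphi|<\delta .
\]
If $\kappa\ge\epsilon/2$ somewhere on $\Gamma$, we can arrange that $\varphi'\ne\varphi$.
\end{proposition}

\begin{proof}
Choose a smooth $\chi:\Omega_T\to[0,1]$ equal to $1$ on $\{\kappa\ge\epsilon/2\}$ and to $0$ on $\{\kappa\le\epsilon/4\}$. Put
\[
\kappa'=(1-\tfrac12\chi^2)\kappa,\qquad D^*=(1-\tfrac12\chi^2)D .
\]
Write $A\approx B$ if $|A-B|\le C\sqrt\epsilon\,\kappa$ pointwise. We perform a number of steps that depends only on $d$, each changing $(U,\varphi)$ by at most $C\sqrt\epsilon$ in $\dist$. It suffices to reach $D'\approx D^*$.

All amplitudes will be supported in $\{\kappa\ge\epsilon/16\}$, which lies in $\W(2\tau_0)$ for some $\tau_0>0$. Nothing changes outside $\W(\tau_0)$, and $\kappa$ has a positive lower bound on $\W(\tau_0)$. Hence the arbitrarily small errors of \S\,\ref{s4} are absorbed in $\approx$. By uniform continuity, so are the errors caused by small displacements of the front, and by replacing a function with its trace inside a thin layer. Finally, if $|\mathsf h|\le C\kappa$, then $\mathsf h(U)\approx\mathsf h(U')$ for all intermediate states $U'$.

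\smallskip\noindent\emph{Step 1: reducing the friction.} By \eqref{contact} and \eqref{friction}, $|f|\le C\eta\kappa$ on $\Gamma$. Expand $f=\sum_{l=1}^df_l\zeta^l$ in the basis \eqref{zeta}. Apply Lemma \ref{lem:bdy} successively for $l=1,\dots,d$, with
\[
\zeta=\zeta^l,\qquad a=\sqrt{\eta\epsilon}\;\chi|_\Gamma,\qquad a_p=-f_l\,\chi|_\Gamma/\sqrt{\eta\epsilon}.
\]
Here $\sigma^2\le C\eta\epsilon\chi^2\le C\eta\chi^2\kappa$ on $\Gamma$. We obtain a subsolution, marked by the index $1$, with
\begin{equation}\label{step1}
f^{(1)}\approx(1-\tfrac12\chi^2)f,\qquad|D_1-D|\le C\eta\chi^2\kappa+C\sqrt\epsilon\,\kappa .
\end{equation}
The front moves as little as we wish, and it will not move again. If $\chi|_\Gamma\not\equiv0$, the first displacement is nonzero, and we take the later ones too small to cancel it.

\smallskip\noindent\emph{Step 2: reducing the defect on the front.} Let $\Delta=D_1-D^*$. By \eqref{step1},
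\begin{equation}\label{Delta}
|\Delta-\tfrac12\chi^2\kappa\,\mathsf d(U)|\le C\eta\chi^2\kappa+C\sqrt\epsilon\,\kappa .
\end{equation}
Take a smooth cutoff $\tilde\chi(y)$, equal to $1$ where $\kappa|_{\Gamma_1}\ge\epsilon/4$ and to $0$ where $\kappa|_{\Gamma_1}\le\epsilon/8$. On each side of $\Gamma_1$ write $\tilde\chi\Delta N_1=\iota(p_\Delta N_1+f_\Delta)$ with $f_\Delta$ horizontal. By \eqref{friction}, \eqref{step1}, and $|N_1-N|\le C\sqrt\epsilon$, we have $f_\Delta\approx0$ and $|p_\Delta|\le C\kappa$. By \eqref{onto}, there is a smooth $Y(y)\in\mathbb D$, vanishing where $\tilde\chi$ does, such that $Y\approx\Delta|_{\Gamma_1}$ and $YN_1=p_\Delta\,\iota N_1$. Consider
\[
a=0,\qquad\Xi=0,\qquad\mathbf U=\big(p_1+\Theta(\vs)p_\Delta,\,u_1,\,s_1\big),\qquad\mathbf Z=\F(\mathbf U)+D_1-\Theta(\vs)Y .
\]
By \eqref{contact}, $\mathbf ZN_1=Z_1N_1$ for all $\vs$. So this is a layer, and Lemma \ref{lem:layer} gives a subsolution with
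\[
D_2\approx D^*+(1-\Theta(\vs))\Delta,\qquad \vs=\lambda(x_d-\varphi_1).
\]
Fix this $\lambda$. The function $\varpi=\frac12(1-\Theta(\vs))\chi^2\kappa$ vanishes in a uniform neighborhood of $\Gamma_1$. Use \eqref{Delta}, and truncate the remainder in $\mathbb E$ radially at the level $C\eta\varpi$. We find a uniformly continuous $\mathbb E$-valued function $\mathsf h$ with
\[
D_2\approx D^*+\mathsf h(U),\qquad|\mathsf h-\varpi\mathsf d|\le C\eta\varpi .
\]
Choose $\eta_*$ so that $C\eta_*\le\eta_1$, with $\eta_1$ from Lemma \ref{lem:dec}.

\smallskip\noindent\emph{Step 3: reducing the defect in the interior.} For each $n\in\mathcal N$ in turn, apply Lemma \ref{lem:int} with the acoustic wave in the direction $n$, taking for $\sigma$ a fine mollification of $\sqrt{\alpha_n(\mathsf h)}$. This produces smooth functions $\omega_n$ and a subsolution with
\[
D_3\approx D^*+\Big(\mathsf h-\sum_n\alpha_n(\mathsf a_n+\omega_n\mathsf r_n)\Big)(U)=D^*+\sum_{e\in\mathcal S}\beta_e\,\mathsf s_e(U).
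\]
By Lemma \ref{lem:dec}, the $\beta_e$ are uniformly continuous and $0\le\beta_e\le C\varpi$. For each $e\in\mathcal S$ in turn, apply Lemma \ref{lem:int} with a shear wave of polarization $e$ and a fine mollification of $\sqrt{\beta_e}$. Since $\mathsf r=0$ for shear waves, we arrive at $D'\approx D^*$.
\end{proof}

\subsection{Proof of Theorem \ref{thm}}
Choose $\theta$ so small that $\theta\sup\mathsf c^\pm\le\varepsilon$ and that the term $C\theta$ in Proposition \ref{prop:init} is at most $\eta_*/4$. This fixes $\delta_1$. We may assume that $\delta_1\le\varepsilon/(1+K)$, so that (S4) implies the first inequality in \eqref{close}.

Put $\kappa_0=G(\tau)$ and $\epsilon_j=2^{-j}G(T)$. Then $\sum_j C_*\sqrt{\epsilon_j}\le4C_*\sqrt{G(T)}$. Choose $T$ so small that this number is less than $\min(\eta_*,\delta_1)/2$. Require also that the subsolution of Proposition \ref{prop:init} satisfies $|D-\kappa_0\mathsf d(U)|\le\frac12\eta_*\kappa_0$ and lies within $\delta_1/2$ of $(U^a,\varphi^a)$. This $T$ depends only on $d,\gamma,K,\varepsilon$.

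Proposition \ref{prop:stage} can now be applied indefinitely. It gives subsolutions $(Z^j,s^j,\varphi^j)$, with $\varphi^0=\varphi^a$, such that
\[
\sup|D^j|\le C\epsilon_j,\qquad\dist\big((U^{j+1},\varphi^{j+1}),(U^j,\varphi^j)\big)\le C_*\sqrt{\epsilon_j}.
\]
Since $\kappa_0=\epsilon_0$ on $\Gamma^a$ at $t=T$, we can arrange that $\delta':=\sup|\varphi^1-\varphi^a|$ lies in $(0,\delta/2)$. We then require $\sup|\varphi^{j+1}-\varphi^j|<2^{-j-1}\delta'$ for $j\ge1$.

It follows that $\varphi^j\to\varphi$ in $C^1$ and $U^{j\pm}_\sharp\to U_\sharp^\pm$ uniformly. The limit is continuous up to the front, has the prescribed data, and satisfies \eqref{close}. Outside $\W(0)$ it coincides with the smooth state of the initial subsolution.

By (S1) and (S2), the piecewise fields $Z^j$ and $\rho^j\Upsilon(s^j)\hat u^j$ are divergence free in $(0,T)\times\R^d$. This holds first for smooth $\Upsilon$, and then for continuous $\Upsilon$ by approximation. They converge boundedly and almost everywhere to $\F(U)$ and $\rho\Upsilon(s)\hat u$. This proves \eqref{Euler} and \eqref{entropy}. On the fronts we have $N^j\cdot\hat u^{j\pm}=0$, and $|p^{j+}-p^{j-}|\le C\epsilon_j$ by \eqref{friction}. Uniform convergence gives \eqref{RH} at every point. Letting $\delta\to0$ produces infinitely many distinct fronts. \qed

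\subsection{Proof of Theorem \ref{thm2}}
(i) Fix $K$ so that \eqref{planar} satisfies the hypotheses of Theorem \ref{thm} strictly, with $T_0=1$. Let $T_1$ be the time given by that theorem for $K$ and $\varepsilon/2$. The scaling $U(X)\mapsto U(\Lambda X)$, $\varphi(y)\mapsto\Lambda^{-1}\varphi(\Lambda y)$ preserves Definitions \ref{def:sheet} and \ref{def:CC}, as well as the bound to be proved. Taking $\Lambda=T/T_1$, we may assume that $T=T_1$.

For small $\delta$, the solutions $U^{a\pm}$ exist on $[0,1]$ and are close to $\bar U^\pm$ in $C^{3d+8}$. Transport the initial front by the flow of $u^{a+}$. The result is the graph of a smooth $\varphi^a$, small in $C^{3d+8}$, for which $h^+=0$. The vanishing of $h^+$ to infinite order determines the Taylor series of a front at $t=0$. So $\varphi^a$ is a formal front, and Theorem \ref{thm} applies.

(ii) This is a relative entropy argument; compare \cite{KVW}. After a Galilean boost, $\bar u^\pm=0$. The function $r=(p/\bar p)^{1/\gamma}$ is a constant multiple of $\rho\,\mathrm e^{s/\gamma}$. By \eqref{entropy}, $\p_tr+\dive(ru)=0$. Together with the energy equation, this shows that
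\[
\mathcal E=\tfrac12\rho|u|^2+\frac{\bar p}{\gamma-1}\big(r^\gamma-1-\gamma(r-1)\big)\qquad\text{satisfies}\qquad\p_t\mathcal E+\dive\big((\mathcal E+p-\bar p)u\big)=0 .
\]
On the range of the solution, $\mathcal E$ is comparable to $|u|^2+|p-\bar p|^2$, so the flux is bounded by a multiple of $\mathcal E$. Gronwall's lemma for $\int\mathrm e^{-|x|}\mathcal E\dd x$ gives $u=0$ and $p=\bar p$. Then \eqref{RH} gives $\varphi=0$, and conservation of mass gives $U^\pm=\bar U^\pm$. \qed

\end{document}
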